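\documentclass[12pt, a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\Run}{\mathrm{Run}}

\title{The Steinitz constant of a normed space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Steinitz constant of a real normed space is the least $t$ such that every finite family of vectors of norm at most $1$ and with sum zero can be ordered so that all partial sums have norm at most $t$.
Since 1980, its largest value in dimension $d$ has been known to lie between $(d+1)/2$ and $d$.

We show that this largest value is $(1/2+o(1))d$.
\end{abstract}

\section{Introduction}

Let $L$ be a real normed space of dimension $d$, with unit ball $B$.

Given a finite family of vectors in $B$ whose sum is zero, we would like to list them as $v_1,\ldots,v_n$ so that every partial sum $v_1+\ldots+v_j$ is short.
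Steinitz \cite{St} proved that the partial sums can be bounded independently of $n$.
The best bound is the Steinitz constant $S(L)$.

Grinberg and Sevast'yanov \cite{GS} proved that $S(L)\le d$ for every $L$, and that $S(l_1^d)\ge (d+1)/2$.
The upper bound was sharpened to $d-1+1/d$ by Sevast'yanov \cite{Se}; in the plane the two bounds then agree, see Banaszczyk \cite{Ban}.
To our knowledge, the factor of two between them for large $d$ has not been reduced since.
Ambrus, B\'ar\'any and Grinberg \cite{ABG} obtained the bound $\lceil d/2\rceil$ for a single partial sum of prescribed length.
For the Euclidean norm, a recent preprint \cite{OA} proves the bound $O(\sqrt d)$; through John's theorem this gives only $O(d)$ for a general norm.
The older literature is surveyed in \cite{Bar}.

We remove the factor of two.

\begin{thm}\label{thm:upper}
There is an absolute constant $C$ such that every real normed space $L$ of dimension $d\ge 2$ satisfies
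$$S(L)\le \frac d2+C\,d^{12/13}\log^2 d.$$
\end{thm}

\begin{thm}\label{thm:sharp}
As $d\to\infty$,
$$\sup_{\dim L=d}S(L)=\Bigl(\frac12+o(1)\Bigr)d.$$
\end{thm}

The lower bound in Theorem \ref{thm:sharp} is the known one, and is recalled in section \ref{sec:lower}.
We do not determine the lower-order term; in particular, we do not know whether $S(L)\le (d+1)/2$ always holds.

The proof starts from the \textit{trapping families} that Lund and Magazinov \cite{LM} introduced for signed sums in the plane.
Their idea is to carry a whole set of possible partial sums, to keep this set in a family that is closed under every possible next step, and to read off the actual choices only afterwards.
Our sets of possibilities consist of all roundings of a vector in $[0,1]^n$ with about $d$ fractional coordinates.
A random rounding lies at expected $l_1$ distance at most about $d/2$ from such a vector, which explains the constant.
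The difficulty is to attain this distance at all times, however large $n$ is.

Section \ref{sec:trap} gives a trapping family that does so when no coordinate stays fractional for long.
Section \ref{sec:round} uses it to round certain increasing sequences of fractional sets, called \textit{chains}.
Sections \ref{sec:path} and \ref{sec:upper} construct chains by induction on scales.
The use of linear dependences to remove fractional coordinates comes from \cite{BG,GS}.
The exponential potential and the trace argument in section \ref{sec:trap} are adapted from algorithmic discrepancy theory \cite{BaG,LRR}.

\medskip

From now on $d$ is sufficiently large, $\eps=d^{-1/13}$, all spaces have dimension at most $d$, and implied constants are absolute.
A family $V$ is a finite set of \textit{elements} $e$, each carrying a vector $v_e\in B$.
We identify subsets of $V$ with their indicator vectors, and write
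$$s(\lambda)=\sum_e\lambda_ev_e,\qquad Z(V)=\{s(\alpha):\alpha\in[-1,1]^V\}.$$
By John's theorem, each space has a Euclidean norm with $|x|\le\|x\|\le d|x|$.
By the bound $S(L)\le\dim L$, applied after subtracting the mean, any $N$ vectors of norm at most $c$ in dimension $p$ can be ordered so that
\begin{equation}\label{eq:GS}
\Bigl\|\sum_{i\le j}x_i-\frac jN\sum_{i\le N}x_i\Bigr\|\le 2cp\qquad(0\le j\le N).
\end{equation}
By Auerbach's lemma, the norm $\|\cdot\|_K$ of a symmetric convex body $K$ has a basis of unit vectors whose coordinate functionals have norm $1$.
Summing over these functionals gives
\begin{equation}\label{eq:mass}
\sum_{e\in V}\|v_e\|_K\le d\qquad\text{whenever } Z(V)\subseteq K.
\end{equation}

\section{Trapping families}\label{sec:trap}

For $\lambda\in[0,1]^V$, call $e$ \textit{empty} if $\lambda_e=0$, \textit{full} if $\lambda_e=1$, and \textit{fractional} otherwise. Put
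$$\Psi(\lambda)=\sum_e 2\lambda_e(1-\lambda_e).$$

Fix integers $2\le m\le\Lambda$ and $T\ge1$.
An opponent takes $\lambda$ from $\mathbf 0$ to $\mathbf 1$ by finitely many operations of two kinds.
\begin{enumerate}
\item In a \textit{fill}, the opponent raises $\lambda$ along a continuous path that is non-decreasing in each coordinate.
\item In a \textit{move}, the opponent names a set $J$ of at most $\Lambda$ fractional elements, a subspace $H\subseteq\mathbb R^J$ with $\dim H\ge m$, and a radius $\rho\in(0,\infty]$.
We answer with $\xi\in H$ such that $\lambda+\xi\in[0,1]^V$ and $|\xi|\le\rho$, and $\lambda$ becomes $\lambda+\xi$.
Either $|\xi|=\rho$ must hold, or some element of $J$ must cease to be fractional.
\end{enumerate}

\begin{lem}\label{lem:trap}
Suppose that, whatever our answers are,
\begin{enumerate}
\item[(a)] $\Psi(\lambda)\le\Lambda$ throughout every fill;
\item[(b)] at most $T$ elements are fractional at any time;
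\item[(c)] an element that is non-empty after a fill is full after at most $T$ further fills.
\end{enumerate}
Let $\Delta=m+8(\Lambda/m)^2\log(24T^2)$.
Then we can answer the moves, and afterwards order $V$, so that every initial segment $A$ satisfies
$$\|A-\lambda\|_1\le\Psi(\lambda)+\Delta+3$$
for some $\lambda$ that occurs during a fill.
\end{lem}

\begin{proof}
Call an element \textit{special} for a fill if it is fractional at the start or at the end of that fill.
In each fill choose at most $2T+1$ \textit{checkpoints}, including both ends, so that the special coordinates rise by at most $1$ in total between consecutive ones.
Number all checkpoints consecutively.
At checkpoint $\tau$, let $\lambda^\tau$ be the current vector and $C_\tau$ the set of special elements.
By (c), all of $C_\tau$ is full within $T'=6T^2$ further checkpoints.

For $e\in C_\tau$ we keep a number $p_{e\tau}$, to be thought of as the probability that $e$ has been listed by checkpoint $\tau$.
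Its initial value is $\lambda^\tau_e$.
A move multiplies it by $(\lambda_e+\xi_e)/\lambda_e$ if $e\in J$.
Thus $p_{e\tau}$ is non-decreasing in $\tau$, and for fractional $e$ the latest of these numbers equals $\lambda_e$.
After the operation that makes $e$ full, we choose a threshold $\zeta\in(0,1]$, and replace each $p_{e\tau}$ by $1$ if it is at least $\zeta$ and by $0$ otherwise.

Let $\kappa=8\Lambda/m$ and $\beta=m^2/(8\Lambda^2)$, so that $\beta\kappa\le1$ and $\beta\kappa\Lambda=m$. Define
$$\varphi_\tau=\exp\sum_{e\in C_\tau}\Bigl(\beta(1-2\lambda^\tau_e)(p_{e\tau}-\lambda^\tau_e)+\beta^2\kappa\,p_{e\tau}(1-p_{e\tau})\Bigr).$$
If $t$ is the latest checkpoint, put $\Phi=\sum_{\tau\le t}(1-1/T')^{t-\tau}\varphi_\tau$.
Let $\mathcal F$ be the family of states with $\Phi\le T'e^{\beta m}$.
It contains the initial state.
We claim that it is \textit{trapping}, in the sense that we can always stay in it.

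\smallskip
\noindent{\bf Case 1: a new checkpoint.}
The old terms are multiplied by $1-1/T'$, and the new term is at most $e^{\beta m}$ by (a).

\smallskip
\noindent{\bf Case 2: a threshold.}
The second derivative of $\varphi_\tau$ in $p_{e\tau}$ is at most $(4\beta^2-2\beta^2\kappa)\varphi_\tau\le 0$.
A uniformly random $\zeta$ preserves the expectation of every $p_{e\tau}$.
Hence some $\zeta$ does not increase $\Phi$.

\smallskip
\noindent{\bf Case 3: a move.}
The answer $\xi$ adds $q_{e\tau}\xi_e$ to $p_{e\tau}$, where $q_{e\tau}=p_{e\tau}/\lambda_e$; put $q_{e\tau}=0$ if $e\notin C_\tau$.
Among the $\xi\in H$ with $\lambda+\xi\in[0,1]^V$ and $|\xi|\le\rho$ that do not increase $\Phi$, take a longest one.
Suppose that it is not a valid answer.

Along the line $\xi+ux$, the term of $\Phi$ indexed by $\tau$ has the form
$$w_\tau\exp\Bigl(u\sum_eg_{e\tau}x_e-u^2\beta^2\kappa\sum_eq_{e\tau}^2x_e^2\Bigr),\qquad w_\tau>0,\quad |g_{e\tau}|\le2\beta q_{e\tau}.$$
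Put $D_e=\sum_\tau w_\tau q_{e\tau}^2$, which is positive for $e\in J$.
Relative to the form $\sum_eD_ex_e^2$, the form $\sum_\tau w_\tau(\sum_eg_{e\tau}x_e)^2$ has trace at most $4\beta^2\Lambda$.
Since $\dim(H\cap\xi^\perp)\ge m/2$, some non-zero $x\in H\cap\xi^\perp$ satisfies
$$\sum_\tau w_\tau\Bigl(\sum_eg_{e\tau}x_e\Bigr)^2\le\beta^2\kappa\sum_eD_ex_e^2.$$
The second derivative of $\Phi$ along $x$ is then negative.
A small step along $x$ or $-x$ decreases $\Phi$ and lengthens $\xi$, a contradiction.
This proves the claim.

\smallskip
The value of $\varphi_\tau$ is final while its coefficient in $\Phi$ is still at least $1/4$, so this value is at most $4T'e^{\beta m}$.
For $p\in\{0,1\}$ and $y\in[0,1]$ we have $|p-y|=2y(1-y)+(1-2y)(p-y)$.
Hence the final values satisfy
\begin{equation}\label{eq:check}
\sum_{e\in C_\tau}|p_{e\tau}-\lambda^\tau_e|\le\sum_{e\in C_\tau}2\lambda^\tau_e(1-\lambda^\tau_e)+\Delta.
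\end{equation}

Now we read off the ordering.
An element that goes from empty to full within one fill is listed when its coordinate reaches $1/2$ in that fill.
Every other element is listed at the first checkpoint $\tau$ with $p_{e\tau}=1$; this is never the first checkpoint of a fill.
An element that becomes empty has all its earlier $p_{e\tau}$ equal to $0$, so it has not yet been listed.
Thus a non-special element always contributes $\min(\lambda_e,1-\lambda_e)\le2\lambda_e(1-\lambda_e)$ to $\|A-\lambda\|_1$.

Up to the next checkpoint, the change in $\lambda$ alters the two sides of \eqref{eq:check} by at most $1$ and $2$, which gives the required bound.
Among the special elements listed at a single checkpoint, put those with $\lambda_e\ge1/2$ first.
Then $\|A-\lambda\|_1$ first falls and then rises, so the bound also holds for the intermediate segments.
\end{proof}

\section{Chains close to a subspace}\label{sec:round}

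A \textit{chain} is a sequence $\mathbf 0=a^0,a^1,\ldots,a^R=\mathbf 1$ in $[0,1]^V$ such that each $a^r$ has at most $2d$ fractional elements, and every element that is non-empty in $a^{r-1}$ is full in $a^r$.
Its $r$-th \textit{block} consists of the elements that are empty in $a^{r-1}$ but not in $a^r$.

\begin{lem}\label{lem:round}
Let $E$ be a subspace of dimension $k$, and let $M\ge d$ be an integer. Suppose that a chain has the following properties.
\begin{enumerate}
\item[(i)] $\|s(a^r)\|\le K$ for all $r$.
\item[(ii)] In any $d$ consecutive blocks, the distances from the vectors to $E$ sum to at most $3$.
\item[(iii)] Each block is a union of at most $M$ sets of diameter at most $d^{-5}M^{-2}$.
\end{enumerate}
Then $V$ has an ordering whose partial sums have norm at most
$$K+k/2+O(\eps k+\eps^{-2}\log M+\eps^{-3}\log d).$$
\end{lem}

\begin{proof}
We describe an opponent for Lemma \ref{lem:trap}, with $m=\lceil\eps k+4/\eps\rceil$ and $\Lambda=k+4m\le 2d$.

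\medskip
\noindent{\bf Step 1: types.}
Partition the $r$-th block into at most $3M$ \textit{types} of diameter at most $d^{-5}M^{-2}$, so that each fractional element of $a^r$ is a type by itself.
Until the last paragraph of the proof, replace each vector by the mean of its type.
This preserves (i) and (ii).

For a type $c$, let $\bar v_c$ be a point of $E$ nearest to its vector, so $\|\bar v_c\|\le2$.
Let $\bar s(\lambda)$ and $\omega(\lambda)$ be defined like $s(\lambda)$, using these nearest points and the distances to $E$, respectively.
For a vector $x$ indexed by types, put $\bar s(x)=\sum_cx_c\bar v_c$.
The elements of a type are always filled one after another in a fixed order, so at most one of them is fractional.

\medskip
\noindent{\bf Step 2: runs.}
In Step 3 some elements will be \textit{held}, and some will be \textit{marked}.
A fractional element that is not held is \textit{loose}, and only loose elements take part in moves.
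We define a recursive procedure $\Run$, each call of which has a set $S$ of types as its support.
Every move is subject to the following side conditions:
\begin{itemize}
\item it preserves $\omega(\lambda)$ and the sum of the marked coordinates;
\item for each call in progress, $\sum\lambda_e\xi_e=0$, where the sum is over the elements whose type is outside the support of that call.
\end{itemize}
At most $1/\eps+1$ calls will be nested, so there are at most $m$ side conditions.
To request a move it therefore suffices to name a subspace of dimension at least $2m$.

To \textit{clean} is to repeat the following while more than $k+2m$ elements are loose: take a set $J$ of $k+2m$ of them, and request a move of infinite radius with $\bar s(\xi)=0$.

The call $\Run(x,I)$ takes a non-negative vector $x$ whose support $S$ has at most $k+1$ types, and an interval $I$ of time.
It begins and ends with at most $k+2m$ loose elements.
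Say that it is \textit{ready} if at most $k+4m-|S|$ loose elements have types outside $S$.
If it is ready at the outset, it performs one fill, adding $x_c$ to each type $c\in S$ at constant speed during $I$, and then cleans.

Otherwise $|S|>2m$.
Put $h=|S|-m-1$ and $\delta=d^{-4}$, and define $A\colon\mathbb R^S\to E$ by $Au=\sum_cu_cx_c\bar v_c$.
Let $\sigma$ be the $h$-th largest singular value of $A$, let $E_1$ be spanned by its first $h$ left singular vectors, and let $P$ be the orthogonal projection onto $E_1$.
Put $t=1/\max(1,\lceil\sigma/\delta\rceil)$, so that $t\sigma\le\delta$.
Divide $x$ and $I$ into $1/t$ equal portions, and treat them in turn.
If the call is ready at the start of a portion, it adds all remaining portions in one fill as above, cleans, and ends.
If not, it does the following two things.

First, if $\sigma>\delta$, it takes a set $J$ of $k+4m-|S|$ loose elements with types outside $S$, and requests a move of radius $d^{-6}$ with $\bar s(\xi)\in E_1$.
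This subspace has dimension at least $|J|-(k-h)\ge2m$.
We have $|\bar s(\xi)|\le2\sqrt{2d}\,d^{-6}$ and $t\sigma\ge\delta/2$.
So there is $u$ with $tAu=-\bar s(\xi)$ and $|u|\le1/d$.
If $\sigma\le\delta$, there is no move, and we put $\xi=0$ and $u=0$.

Second, consider the polytope of all $z\ge0$ in $\mathbb R^S$ for which $PAz$ and $\sum_cz_c$ take the same values as at $\mathbf 1+u$.
Write $\mathbf 1+u=\sum_i\theta_iz^i$ as a convex combination of at most $|S|$ of its vertices.
Each vertex has at most $h+1=|S|-m$ non-zero coordinates.
Divide the time of the portion in the proportions $\theta_i$, and call $\Run$ on the vectors $(\theta_it\,z^i_cx_c)_c$ in turn.

\smallskip
The support loses at least $m\ge\eps(k+1)$ types at each level, which gives the stated bound on nesting. We need three more properties.
\begin{enumerate}
\item[(R1)] The fills of $\Run(x,I)$ add between $x_c/2$ and $2x_c$ to type $c$.
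\item[(R2)] When a fraction $\phi$ of $I$ has elapsed, the change that the call has made to $\bar s(\lambda)$ is within $1$ of $\phi\,\bar s(x)$. At the end it equals $\bar s(x)$.
\item[(R3)] A call, together with its descendants, performs at most $d^{16/\eps}$ fills.
\end{enumerate}
For (R1), each level changes the amounts by factors between $1-1/d$ and $1+1/d$.

For (R2), note that $tA(\mathbf 1+u)=t\bar s(x)-\bar s(\xi)$, and that
$$|tAz^i-tA(\mathbf 1+u)|\le t\sigma\,|z^i-\mathbf 1-u|\le4|S|\delta.$$
So each level adds a Euclidean error of at most $(4|S|+1)\delta$, which vanishes at the end of each portion.

For (R3), consider the sum of $\lambda_e^2$ over the elements that are initially loose and have types outside $S$.
During the call they change only by moves.
By the side conditions their sum of squares never decreases, and it is at most $2d$.
Each move that the call requests for a portion either raises it by $d^{-12}$, or makes one of these elements non-fractional for the rest of the call.
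So there are at most $3d^{13}$ such moves, and at most $d^{15}$ direct subcalls.
Now use the bound on nesting.

\medskip
\noindent{\bf Step 3: the schedule.}
Put
$$N=\lceil d^{17/\eps}\rceil M^2,\qquad q=2d^4M^2N,\qquad\gamma=\frac1{3dMq},\qquad Q=\frac{8N}\gamma.$$
A \textit{period} consists of $q$ \textit{rounds}, a \textit{stage} of $3M$ periods, and an \textit{epoch} of $d^3M$ stages.
In stage $r$ the target is $a=a^r$, where $a^r=\mathbf 1$ for $r>R$.
We stop when $\lambda=\mathbf 1$.

The fractional elements of the target are held.
The \textit{remainder} of a type is $y_c=\sum_{e\in c}(a_e-\lambda_e)$.
In stage $r$, a type is \textit{active} if it lies in one of the first $r$ blocks and is not full.
It is \textit{huge} if, in addition, at least $Q$ of its elements are not full.

At the start of an epoch, mark the active types from blocks of earlier epochs that are not huge.
At the end of the epoch, one extra fill makes the marked types full.

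If more than $8d/(\gamma q)=24d^2M$ types are huge at the start of a period, one of them is \textit{retired} during that period.
To choose it, apply \eqref{eq:mass} to the vectors $y_c\bar v_c$ of the huge types and to the zonotope that they generate.
One of them has norm at most $\gamma q/8$ in this zonotope.
Calling its type $c_0$ and its present remainder $Y$, we obtain
$$Y\bar v_{c_0}=\sum_{c\ne c_0}z_c\bar v_c,\qquad|z_c|\le\gamma q\,y_c/4,$$
where $z_c=0$ unless $c$ is huge.
The elements of $c_0$ are held during the period.

At the start of a round, put $x_c=\gamma y_c$.
If $c_0$ is being retired, put instead
$$x_{c_0}=\frac Yq,\qquad x_c=\gamma y_c-\Bigl(\frac1q-\frac{\gamma y_{c_0}}Y\Bigr)z_c\quad(c\ne c_0).$$
In both cases $\bar s(x)=\gamma\,\bar s(a-\lambda)$.

The round begins with one fill that adds $x_c$ to every active type $c\ne c_0$ with $y_c<2N$, followed by cleaning.
Let $x'$ be the restriction of $x$ to the other active types different from $c_0$.
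The non-negative vectors on these types with the same $\bar s$ and the same coordinate sum as $x'$ form a polytope, whose vertices have at most $k+1$ non-zero coordinates.
Write $x'=\sum_i\theta_ix^i$ as a convex combination of vertices, using as few as possible.
Divide a unit of time in the proportions $\theta_i$, and call $\Run$ on the vectors $\theta_ix^i$ in turn.
Over the same unit of time, and as part of the same fills, add $x_{c_0}$ to $c_0$ at constant speed.

\medskip
\noindent{\bf Step 4: the hypotheses of Lemma \ref{lem:trap}.}
The following statements hold by induction over the rounds.

A retired type is full at the end of its period.
A stage brings at most $3M$ new types and has $3M$ periods, so at most $25d^2M$ types are ever huge.
An active type either comes from the current or the previous epoch, or was huge at the start of the previous epoch.
Hence at most $d^4M^2$ types are active.
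So the first fill of a round adds at most $2N\gamma d^4M^2\le1$ in total, and by (R3) a round has at most $N$ fills.

Between two fills, moves can raise a type by at most $1$.
A type with $n_c\ge Q$ non-full elements at the start of a period, unless it is retired, therefore gains at most $4\gamma qn_c+qN\le 5\gamma qn_c$ during that period.
Its remainder stays above $n_c/2$.
It follows that $\gamma y_c/2\le x_c\le2\gamma y_c$ for all $c\ne c_0$.
A type $c\neq c_0$ with $y_c\ge2N$ gains at most $4\gamma y_c+N\le y_c$ in a round.
Thus all fills are possible, and $\lambda\le a$ throughout.
Moreover, by (R1),
\begin{equation}\label{eq:progress}
\text{the fills of a round add at least $\gamma y_c/4$ to each type $c$.}
\end{equation}

The marked types start an epoch with total remainder at most $d^4M^2Q$, and moves preserve this total.
By \eqref{eq:progress} it shrinks by a factor $\exp(-d^2M/4)$ during the epoch.
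So the extra fill adds at most $1$.

If a type is huge at the start of a round, then by \eqref{eq:progress} some fill of that round adds at least $1$ to it, and makes its first non-full element full.
Together with the marking, this shows that the process ends, and that a non-empty element is full by the end of the next epoch.
So (b) and (c) hold with $\log T=O(\log M+\eps^{-1}\log d)$.

A fractional element of $a^r$ receives at most $1/d$ in stage $r$.
Hence these elements contribute at most $4$ to $\Psi$ during that stage and at the start of the next.
During a fill of a run at most $k+4m$ elements are loose, because the call is ready.
Every other fill adds at most $1$, and starts with at most $k+2m+1$ fractional elements apart from those of the current and previous targets.
Therefore, throughout every fill,
$$\Psi(\lambda)\le k/2+2m+11\le\Lambda.$$

\medskip
\noindent{\bf Step 5: the partial sums.}
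Let $b$ start at $\mathbf 0$ and be replaced by $b+\gamma(a-b)$ in every round.
It is a convex combination of targets, so $\|s(b)\|\le K$.
Each round multiplies $\bar s(\lambda-b)$ by $1-\gamma$, and the extra fill of an epoch changes it by at most $2$.
Thus $\|\bar s(\lambda-b)\|\le4$ between rounds.
By (R2), we have $\|\bar s(\lambda-b)\|=O(1)$ also within a round, if $b$ is interpolated linearly in time.

By \eqref{eq:progress} and the side conditions, $\omega(a-\lambda)$ shrinks by a factor $e^{-1/(4d)}$ during each stage, and so does $\omega(a-b)$.
By (ii), any $d$ consecutive changes of target add at most $6$ to them.
Hence both are $O(1)$, and
$$\|s(\lambda)\|\le\|s(b)\|+\|\bar s(\lambda-b)\|+\omega(a-\lambda)+\omega(a-b)\le K+O(1).$$

Since $\Lambda/m=O(1/\eps)$, Lemma \ref{lem:trap} gives an ordering in which each initial segment $A$ satisfies
$$\|A-\lambda\|_1\le k/2+O(\eps k+\eps^{-2}\log M+\eps^{-3}\log d)$$
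for one of these vectors $\lambda$.
The required bound follows from
\begin{equation}\label{eq:sym}
\|s(A)\|\le\|s(\lambda)\|+\|A-\lambda\|_1.
\end{equation}

It remains to restore the original vectors.
Within each type, use them in an order for which the partial sums of their differences from the mean have norm at most $d\cdot d^{-5}M^{-2}$.
The segment $A$ contains a non-empty proper part of at most $d^4M^2+\|A-\lambda\|_1$ types.
So the additional error is at most $1+d^{-4}\|A-\lambda\|_1$.
\end{proof}

\section{Chains along a prescribed path}\label{sec:path}

After a few elements are discarded, any family can be made to follow a path whose velocity is close to constant.

\begin{lem}\label{lem:path}
Let $R\le\exp(d^{3/2})$ be a positive integer, and let the elements of a family $W$ be colored with at most $R$ colors.
There is $U\subseteq W$ with $|W\setminus U|\le d^8R$ and the following property.
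Suppose that $y_0=0$, $y_R=s(U)$ and
$$y_r-y_{r-1}\in\frac1R\bigl(s(U)+d^{-2}Z(U)\bigr)\qquad(1\le r\le R).$$
Then $U$ has a chain with $\|s(a^r)-y_r\|\le1$ for all $r$, in which the elements that change from $a^{r-1}$ to $a^r$ have at most $d^8$ colors.
\end{lem}

\begin{proof}
Put $\ell=1/(d^5R)$.
Starting from $U=W$, delete elements one at a time as long as some vector of $U$ has norm greater than $\ell$ with respect to $B+Z(U)$.
Suppose that $j=d^8R$ deletions have been made.
Call the deleted vectors $u_1,\ldots,u_j$, the latest first, and put $K_i=B+Z(\{u_1,\ldots,u_i\})$.
Then $\|u_i\|_{K_i}>\ell$, so the chords of $K_i$ parallel to $u_i$ are shorter than $2|u_i|/\ell$.
Each is longer by $2|u_i|$ than the corresponding chord of $K_{i-1}$.
Hence $\operatorname{vol}K_{i-1}\le(1-\ell)\operatorname{vol}K_i$.
As $K_j\subseteq(j+1)B$, this gives $d^3=j\ell\le d\log(j+1)$, which is false.
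So the deletions stop earlier.

Let $K=B+Z(U)$, and let $p$ be the dimension of the space.
Take an Auerbach basis $b_1,\ldots,b_p$ of $K$, and write $b_i=s(\alpha^i)+z_i$ with $\alpha^i\in[-1,1]^U$ and $z_i\in B$.
Share each element $e$ among $2p$ classes $(i,\pm)$ in the proportions $(1\pm\alpha^i_e)/(2p)$.
A vertex of the polytope of all sharings with the same $2p$ vector sums splits at most $2p^2$ elements.
Assigning these arbitrarily, we partition $U$ into classes whose sums differ from $(s(U)\pm(b_i-z_i))/(2p)$ by errors of total $K$-norm at most $4p^2\ell$.

Cut each class into monochromatic \textit{chunks}, in each of which the $K$-norms sum to at most $2\ell$.
By \eqref{eq:mass}, $R+d/\ell\le2d^6R$ chunks suffice.
Add empty chunks to have exactly $2d^6R$, and order them by \eqref{eq:GS} for the norm $\|\cdot\|_K$.
Give each class a clock running through $[0,1]$.
It devotes equal time to each chunk, and fills the elements of the chunk continuously, one after another.
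At clock time $\phi$, the sum filled is within $(4p+4)\ell$ of $\phi$ times the sum of the class, in the $K$-norm.

Let $a(t,h)$ be the fractional set obtained by setting clock $(i,\pm)$ to $t\pm h_i$. Then
$$s(a(t,h))=t\,s(U)+\frac1p\sum_ih_i(b_i-z_i)+\eta(t,h),$$
where $\eta$ is continuous and $\|\eta\|_K\le20p^2\ell$.

Write $y_r=(r/R)s(U)+\frac1p\sum_ih^r_ib_i$.
Then $h^0=h^R=0$ and $\|h^r-h^{r-1}\|_\infty\le1/(dR)$.
For $0<r<R$, all clock settings lie in $[0,1]$ when $t=r/R$ and $\|h-h^r\|_\infty\le1/(dR)$.
With $\eta$ written in the basis $(b_i)$, the map $h\mapsto h^r-p\,\eta(r/R,h)$ takes this cube into itself, because $20p^3\ell\le1/(dR)$.
Let $h$ be a fixed point, given by Brouwer's theorem, and put $a^r=a(r/R,h)$.
Then $s(a^r)-y_r=-\frac1p\sum_ih_iz_i\in B$.

Put $a^0=\mathbf 0$ and $a^R=\mathbf 1$.
From $a^{r-1}$ to $a^r$ each clock advances by at least $1/(2R)$ and at most $2/R$.
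Each class has at most one fractional element, and its chunk is completed in the next step.
So this is a chain, and each step meets at most $2d(4d^6+2)\le d^8$ chunks.
\end{proof}

\section{Upper bound on $S(L)$}\label{sec:upper}

Let $S(p,n)$ be the best bound in Steinitz's theorem for at most $n$ vectors in spaces of dimension at most $p$, so that $S(p,n)\le p$. Put
$$w=d^{7/13},\qquad n_0=\exp(50\,d^{10/13}\log d).$$
The next lemma factors out the directions in which $Z(V)$ is longest, at a cost of about $1/2$ for each.

\begin{lem}\label{lem:step}
Let $V$ be a family of $n\ge n_0$ vectors with sum zero, in dimension $p\le d$.
There are integers $0\le f\le p$ and $n'\le e^{-w}\min(n,d^{50d})$ such that $V$ has an ordering whose partial sums have norm at most
$$S(p-f,n')+\bigl(1/2+O(\eps)\bigr)f+O(d^{6/13}\log d).$$
\end{lem}

\begin{proof}
We may assume that $V$ spans the space.
Take a centered ellipsoid $\mathcal E$ with $\mathcal E\subseteq Z(V)\subseteq d\mathcal E$.
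Let its semi-axes be $\sigma_iu_i$, where the $u_i$ are orthonormal.
Put $n_*=\min(n,d^{50d})$.
The range $[n_*e^{-2w},n_*e^{-w}]$ contains $\Omega(w/\log d)$ disjoint intervals $[\theta,d^{100}\theta)$ with $\theta$ a power of $d^{100}$.
Fix one that contains only $g=O(d^{6/13}\log d)$ of the $\sigma_i$.
Let $f$ be the number of $\sigma_i\ge d^{100}\theta$, and let
$$E=\operatorname{span}\{u_i:\sigma_i\ge\theta\},\qquad k=\dim E=f+g.$$
Put $R_1=d^{46}\theta$, $n'=d^{56}\theta$ and $R_2=d^{57}\theta$.

\medskip
\noindent{\bf Step 1: a partition of $V$.}
Since $\sum_e|\langle v_e,u_i\rangle|\le d\sigma_i$, the distances from the vectors to $E$ sum to at most $d^3\theta$.
Let $W$ consist of the elements within $d^{-42}$ of $E$; then $|V\setminus W|\le d^{45}\theta$.
Color $W$ with at most $\theta$ colors, as follows.

\smallskip
\noindent\textit{Case A: $d^{43k}\le\theta$.}
The set $2B\cap E$ is covered by at most $(1+4d^{42})^k\le\theta$ balls of radius $d^{-42}$.
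So we can take color classes of diameter at most $d^{-41}$.

\smallskip
\noindent\textit{Case B: $d^{43k}>\theta$.}
Take color classes of size at most $\lceil n/\theta\rceil$.
Here $\theta\ge n_*e^{-2w}$ forces $n=n_*$, so $n/\theta\le e^{2w}$.
Also $n\ge n_0$ forces $k\ge d^{10/13}$.

\smallskip
Refine the coloring, adding at most $d^{45}\theta$ colors, so that the distances to $E$ sum to at most $2d^{-42}$ in each class.
Lemma \ref{lem:path} with $R=R_2$ gives $U\subseteq W$ with $|W\setminus U|\le d^{65}\theta$.
Recolor $W\setminus U$ with at most $R_1$ classes of size at most $d^{20}$.
Lemma \ref{lem:path} with $R=R_1$ gives $G\subseteq W\setminus U$.
Let $X=V\setminus(U\cup G)$. Then
$$|X|\le d^{55}\theta,\qquad|V\setminus U|\le d^{66}\theta.$$

\medskip
\noindent{\bf Step 2: a quotient.}
If $\sigma_i\ge d^{100}\theta$, then $d^{100}\theta u_i\in Z(U)+Z(V\setminus U)$.
So there is $u_i'\in(d^{100}\theta)^{-1}Z(U)$ with $\|u_i'-u_i\|\le d^{-34}$.
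Let $F$ be the span of these $u_i'$.
Since $\|\sum_i\xi_iu_i'\|\ge\|\xi\|_1/d$, we have $\dim F=f$ and
\begin{equation}\label{eq:F}
F\cap B\subseteq(d^{99}\theta)^{-1}Z(U).
\end{equation}
Write $\|\cdot\|'$ for the quotient norm modulo $F$.
Let $E'$ be the image in the quotient of the span of the remaining $g$ axes of $E$.
Each vector $v_e$ of $W$ is within $d^{-42}+2d\cdot d^{-34}\le d^{-32}$ of a point $\tilde v_e\in E'$, and $\|\tilde v_e\|'\le2$.

We now give each element of $X\cup G$ a time in $(0,1]$.
Let $X_t$ and $G_t$ denote the elements of $X$ and $G$ with time at most $t$.

\medskip
\noindent{\bf Step 3: times for $X$.}
Add zero vectors to $X$ until there are $n'$ vectors.
Their mean has norm at most $1/d$.
Subtract it, order the resulting vectors optimally in the quotient, and give the $j$-th one the time $j/n'$.
The partial sums have quotient norm at most $(1+1/d)S(p-f,n')$. Hence
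\begin{equation}\label{eq:X}
\|s(X_t)-t\,s(X)\|'\le S(p-f,n')+2\qquad(0\le t\le1).
\end{equation}

\medskip
\noindent{\bf Step 4: times for $G$.}
Take a chain on $G$ that follows $y_r=(r/R_1)s(G)$.
Each step changes at most $d^{28}$ elements.
On so few elements, replacing $v_e$ by $\tilde v_e$ changes a combination with coefficients in $[-1,1]$ by at most $1$ in the quotient.

In the $r$-th term of the chain, modify the fractional coordinates, preserving the corresponding combination of the $\tilde v_e$, until at most $g$ of them are fractional.
Round these down.
This gives nested sets $A_r$ with $\|s(A_r)-y_r\|'\le2g+2$ and $|A_r\setminus A_{r-1}|\le d^{28}$.
Order $A_r\setminus A_{r-1}$ by applying \eqref{eq:GS} to the $\tilde v_e$, and space its times equally in $((r-1)/R_1,r/R_1]$. Then
\begin{equation}\label{eq:G}
\|s(G_t)-t\,s(G)\|'=O(g+1)\qquad(0\le t\le1).
\end{equation}

\medskip
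\noindent{\bf Step 5: a chain on $V$.}
Put $t_r=r/R_2$.
An interval $(t_{r-1},t_r]$ contains the times of at most $d^{17}+1$ elements of $G$.
Any $d$ consecutive intervals contain the time of at most one element of $X$.

By \eqref{eq:X}, \eqref{eq:G} and $s(V)=0$, there are $z_r\in F$, with $z_0=z_{R_2}=0$, such that
$$\|s(X_{t_r})+s(G_{t_r})+t_r\,s(U)+z_r\|\le K,\qquad K=S(p-f,n')+O(g+1).$$
Comparing consecutive values of $r$, and using $\|s(U)\|\le|V\setminus U|\le d^9R_2$, we get
$$\|z_r-z_{r-1}\|\le2K+d^{17}+2+d^9\le d^{18}.$$
By \eqref{eq:F}, the path $y_r=t_r\,s(U)+z_r$ satisfies the condition of Lemma \ref{lem:path}.
Take a chain on $U$ that follows it, and add $X_{t_r}\cup G_{t_r}$ to its $r$-th term.
This is a chain on $V$ with $\|s(a^r)\|\le K+1$.

We check the other hypotheses of Lemma \ref{lem:round}.
In $d$ consecutive blocks, the distances to $E$ sum to at most $d\,(2d^8+d^{17}+1)d^{-42}+1\le3$, which is (ii).
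In Case A, (iii) holds with $M=d^{18}$.
In Case B it holds, using singletons, with $M=d^{18}\lceil n/\theta\rceil$; then $\eps^{-2}\log M=O(d^{9/13})=O(\eps k)$.
In both cases Lemma \ref{lem:round} gives the bound
$$K+k/2+O(\eps k+d^{3/13}\log d).$$
Since $k=f+g$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For bounded $d$ the theorem follows from $S(L)\le d$, so let $d$ be large.

For a family of $n\le n_0$ vectors in dimension $p\le d$, apply Lemma \ref{lem:round} to the chain $\mathbf 0,\mathbf 1$.
Take $E$ to be the whole space, $K=0$ and $M=\max(n,d)$.
This gives the case $j=0$ of the estimate
$$S(p,n_0e^{jw})\le\Bigl(\frac12+C'\eps\Bigr)p+C'd^{12/13}\log d+C'j\,d^{6/13}\log d,$$
where $C'$ is an absolute constant.
Lemma \ref{lem:step} proves the estimate for all $j$ by induction.

Choose $j=O(d^{6/13}\log d)$ with $n_0e^{jw}\ge d^{50d}$.
One more application of Lemma \ref{lem:step} reduces a family of any larger size to this case.
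Since $\eps d=d^{12/13}$, the resulting bound is $d/2+O(d^{12/13}\log^2d)$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We recall two standard examples; see \cite{Bar,GS}.

In $l_1^d$, take the vectors $e_1,\ldots,e_d$ and $d$ copies of $-(e_1+\ldots+e_d)/d$.
In any ordering, some partial sum contains exactly $j=\lfloor d/2\rfloor$ of these copies.
Each of its coordinates is $-j/d$ or $1-j/d$, so its norm is at least $\lfloor d/2\rfloor$.
With Theorem \ref{thm:upper}, this proves Theorem \ref{thm:sharp}.

The bound $d$ of \cite{GS} remains valid when $B$ is a convex body that is not centrally symmetric, but Theorem \ref{thm:upper} does not.
Let $B$ be a simplex whose vertices $v_0,\ldots,v_d$ sum to zero.
In any ordering of the vertices, the $d$-th partial sum is $-v_i$ for some $i$, and $-v_i\in tB$ only for $t\ge d$.
So the use of symmetry in \eqref{eq:sym}, where the coefficients $A-\lambda$ have both signs, cannot be avoided.

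\end{document}
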